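\documentclass[12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tor}{Tor}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title{Twisted forms of free algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A twisted form of a free algebra is an algebra that becomes free over a finite
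Galois extension of the ground field. In ranks one and two such an algebra is
known to be free itself. We show that this fails in higher rank. For every
nontrivial finite Galois extension $K/F$ and every $n\ge [K:F]+2$ we construct
infinitely many pairwise nonisomorphic $F$-algebras $S$ with
$K\otimes_F S\cong K\langle x_1,\dots,x_n\rangle$. None of them is a free
product of two proper subalgebras. In particular, every complex free algebra of
finite rank at least four has infinitely many real forms. The same construction
provides every nontrivial finite group, including the group of order two, with
infinitely many pairwise nonconjugate nonlinearizable actions on a complex free
algebra.
\end{abstract}

\maketitle

\section{Introduction}

This paper answers the following question: if an algebra becomes free over a
separable extension of the ground field, must it be free? Algebras are always
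associative and unital, and the free algebra of rank $n$ over a field $K$ is the
algebra $K\langle x_1,\dots,x_n\rangle$ of noncommutative polynomials. For two
generators the answer is classical.

\begin{theorem}\label{t:two}
{\bf (Kambayashi, Czerniakiewicz, Makar-Limanov)}
Let $K/F$ be a finite Galois extension and let $S$ be an $F$-algebra. If
$K\otimes_F S\cong K\langle x,y\rangle$, then $S\cong F\langle x,y\rangle$.
\end{theorem}

Indeed, Kambayashi \cite{Kam} proved the corresponding statement for the
polynomial algebra, which amounts to the triviality of
$H^1(\Gal(K/F),\Aut K[x,y])$, and abelianization identifies
$\Aut K\langle x,y\rangle$ with $\Aut K[x,y]$ by \cite{Cze,ML1}. In rank one the
statement follows from Hilbert's Theorem 90. Separability is needed even there
\cite{Rus}.

\begin{definition}
Let $K/F$ be a finite Galois extension. An $F$-algebra $S$ is a
{\bf $K/F$-form} of $K\langle x_1,\dots,x_n\rangle$ if
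$K\otimes_F S\cong K\langle x_1,\dots,x_n\rangle$ as $K$-algebras. The form is
{\bf trivial} if $S$ is a free $F$-algebra.
\end{definition}

The existence of nontrivial forms is the noncommutative version of the problem
of separable forms of affine space; see \cite{Kra,ADWW} for the circle of
questions to which that problem belongs. Theorem \ref{t:two} rests on the
amalgamated product structure of the automorphism group in two variables, and we
know of no earlier result on separable forms of free algebras of rank greater
than two.

A form is the same thing as a semilinear action of the Galois group on the free
algebra. Our question is therefore closely related to the linearization problem.
An action of a finite group on a free $K$-algebra by $K$-algebra automorphisms is
{\bf linearizable} if it preserves the linear span of some set of free
generators. In rank two and characteristic zero every such action is linearizable
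\cite{Coh1}. Naurazbekova and Umirbaev \cite{NU} recently found a
nonlinearizable action of $S_3$ on a free metabelian algebra, and recorded the
case of free algebras as open. Derksen and Vol\v{c}i\v{c} \cite{DV} found an
automorphism of order two of the free skew field whose fixed skew field is not
free. For polynomial algebras, nonlinearizable actions were first obtained by
Schwarz \cite{Sch} from nontrivial equivariant vector bundles. His method works
for some finite groups, such as $S_3$ \cite{FM}. It gives nothing for abelian
groups, whose equivariant bundles over complex representations are trivial
\cite{MMP}. Nor do vector bundles over affine space produce forms of affine
space, because of the Quillen--Suslin theorem \cite{Qui,Sus}.

We will see that over a free algebra both obstacles disappear once vector bundles
are replaced by bimodules. Our examples are tensor algebras of a bimodule $E$ over
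a free algebra $A$. A finite group $G$ acts on $A$ and on $E$, and $E$ is free,
but its relations prevent the leading terms of a $G$-invariant element from
cancelling under any homomorphism to a free bimodule. Several ingredients have
well-known models. The bimodule is patterned on the nonfree projective ideals of
Ojanguren and Sridharan \cite{OS} and of Stafford \cite{Sta}. Real vector bundles
with isomorphic complexifications were used by Dubouloz, Freudenburg and
Moser-Jauslin \cite{DFM} to construct varieties with infinitely many real forms.
Finally, we recover $A$ from the tensor algebra by means of kernels of
derivations, in the spirit of the invariants of Makar-Limanov \cite{ML2} and
Derksen \cite{Der}, but with double derivations in place of locally nilpotent
ones.

\subsection*{Main results and outline of the paper}
The main result is Theorem \ref{t:forms}: \emph{for every nontrivial finite Galois
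extension $K/F$ and every $n\ge[K:F]+2$, the free $K$-algebra of rank $n$ has
infinitely many pairwise nonisomorphic $K/F$-forms.} There is no restriction on
the characteristic or on the size of $F$. For quadratic extensions, such as
$\mathbb C/\mathbb R$, this decides the existence of nontrivial forms in every
finite rank except three.

Section \ref{s:prelim} fixes the notation and gives a criterion for a double
derivation to be inner. In Section \ref{s:constr} we construct the bimodule $E$
and prove that its tensor algebra $B$ is free. Section \ref{s:key} contains Lemma
\ref{l:key}, the statement about leading terms on which the rest depends. We use
it in Section \ref{s:der} to characterize $A$ inside $B$ in terms of the action of
$G$ (Theorem \ref{t:char}), and in Section \ref{s:iso} to tell our examples apart.
Forms are treated in Section \ref{s:forms}, where Example \ref{ex:real} presents
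a nontrivial real form of rank four by generators and relations. In Section
\ref{s:groups} we deduce that \emph{every nontrivial finite group acts
nonlinearizably on a complex free algebra}, in infinitely many ways (Theorem
\ref{t:groups}). For the group of order two, rank four suffices.

\section{Preliminaries}\label{s:prelim}

Here we set up the terminology on derivations and filtrations, and introduce a
right ideal that will be used throughout.

Let $K$ be a field. Unadorned tensor products are over $K$, derivations are
$K$-linear, and $K$ acts centrally on all bimodules. Let $X$ be a set of
$m\ge2$ letters, two of which are called $x$ and $y$, and let
$$A=K\langle X\rangle=A_0\oplus A_1\oplus\cdots$$
with the usual grading. Every submodule of a free right $A$-module is free
\cite[Chapter 2]{Coh2}. We regard $A$-bimodules as left modules over
$$R=A\otimes A^{\op},\qquad (u\otimes v)\cdot s=usv.$$
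Comparing leading pairs of words shows that $R$ is a domain. Since $R$ maps onto
$K$, free $R$-modules have a well-defined rank. For a vector space $V$, the right
$A$-module $V\otimes A$ is free, so nonzero elements of $A$ can be cancelled on
the right in it. We will use this often.

If $B$ is an algebra and $V$ is a left $B$-module, then $V\otimes B$ is a
$B$-bimodule via $u(s\otimes c)v=us\otimes cv$. A {\bf double derivation} of $B$
is a derivation $B\to B\otimes B$. It is {\bf inner} if it has the form
$$\ad_\mu(u)=u\mu-\mu u,\qquad \mu\in B\otimes B.$$
A double derivation of a free algebra can be prescribed arbitrarily on free
generators. Similarly, a double derivation of a free product can be prescribed
independently on the factors.

Let $E$ be an $A$-bimodule. For $s\in E$ and
$\mu=\sum_i\mu_i'\otimes\mu_i''\in A\otimes A$ we write
$s\mu=\sum_i s\mu_i'\otimes\mu_i''\in E\otimes A$. Adapting the terminology of
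\cite{CQ}, we call a pair $(\theta,\nabla)$ a {\bf connection} on $E$ if $\theta$
is a double derivation of $A$ and $\nabla:E\to E\otimes A$ is a linear map with
$$\nabla(usv)=u\nabla(s)v+us\,\theta(v)\qquad (u,v\in A,\ s\in E).$$
For instance, $\ad_\mu$ and $s\mapsto s\mu$ form a connection. Two connections
with the same $\theta$ differ by a bimodule homomorphism.

A {\bf filtered bimodule} is an $A$-bimodule $M$ which is the union of an
increasing chain of subspaces $M_{\le p}$, $p\in\Z$, such that
$$M_{\le -1}=0\quad\mbox{and}\quad A_i\,M_{\le p}\,A\subseteq M_{\le p+i}.$$
Note that only multiplication from the left raises the degree. For $0\ne s\in M$
let $\deg s$ be the least $p$ with $s\in M_{\le p}$. The class of $s\in M_{\le p}$
in the component $M_{\le p}/M_{\le p-1}$ of $\gr M$ is denoted by $[s]_p$.
Accordingly, a free bimodule $L=A\otimes V\otimes A$ will always be graded by
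$L_p=A_p\otimes V\otimes A$.

Now fix an integer $N\ge2$ and consider the words
\begin{equation}\label{e:words}
x^iy\ \ (2\le i\le N),\qquad yuyx\,y^{*}\ \ (u\in X),\qquad
ux\,y^{*}\ \ (u\in X\setminus\{x,y\}).
\end{equation}
Each $y^*$ stands for an arbitrary nonnegative power of $y$, chosen separately for
each word. These powers will be needed only in Section \ref{s:groups}. There are
$$d=N+2m-3\ge3$$
words in \eqref{e:words}. We enumerate them as $w_j$, $j\in\Z/d\Z$, with
$w_0=x^Ny$. Given a nonzero $\alpha\in K$, set
\begin{equation}\label{e:ell}
\ell_0=1+\alpha w_0,\qquad \ell_j=\alpha w_j\ \ (j\ne0),\qquad
J=\sum_j\ell_jA.
\end{equation}

\begin{lemma}\label{l:indep}
The elements $\ell_j$ are right linearly independent over $A$, and $J\cap yJ=0$.
\end{lemma}

\begin{proof}
Call two words comparable if one is a prefix of the other. The words $w_j$ are
pairwise incomparable, and hence so are the words $yw_j$. If $yw_j$ were
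comparable with some $w_k$, then $w_k$ would be of the second type in
\eqref{e:words}, and $w_j$ would be comparable with $uyx$ for some $u\in X$. This
is impossible, since words of the first and third type have second letter $x$,
and words of the second type have third letter $y$. So the leading words of the
$2d$ elements $\ell_j$, $y\ell_j$ in the degree-lexicographic order are pairwise
incomparable. These elements are therefore right linearly independent.
\end{proof}

\begin{lemma}\label{l:inner}
If a double derivation $\theta$ of $A$ satisfies $\theta(\ell_j)\in J\otimes A$
for all $j$, then $\theta$ is inner.
\end{lemma}

\begin{proof}
For $u\in X$ write $\theta(u)=\sum_{i\le p}\theta_i(u)$ with
$\theta_i(u)\in A\otimes A_i$. We use induction on $p$. If $p<0$, then
$\theta=0$, so let $p\ge 0$.

Write $w_j=u_1u_2\cdots u_k$ with $u_i\in X$. The components of $\theta(w_j)$ in
$A\otimes A_{p+k-1}$ and in $A\otimes A_{p+k-2}$ are
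$$\theta_p(u_1)u_2\cdots u_k\quad\mbox{and}\quad
\big(\theta_{p-1}(u_1)u_2+u_1\theta_p(u_2)\big)u_3\cdots u_k.$$
Both lie in $J\otimes A$, and we may cancel on the right in $(A/J)\otimes A$. For
every $u\in X$, some $w_j$ begins with $u$ and some $w_j$ begins with $yu$. Hence
\begin{equation}\label{e:inner}
\theta_p(u)\in J\otimes A\quad\mbox{and}\quad
\theta_{p-1}(y)u+y\theta_p(u)\in J\otimes A\qquad(u\in X).
\end{equation}
By Lemma \ref{l:indep} there is a linear map $\tau:A\to J$ such that $\tau(v)=0$
and $\tau(yv)=v$ for all $v\in J$. Put
$$\mu=(\tau\otimes\id)\big(\theta_{p-1}(y)\big)\in J\otimes A_{p-1}.$$
Applying $\tau\otimes\id$ to the second expression in \eqref{e:inner}, and using
the first, we get $\mu u+\theta_p(u)=0$ for all $u\in X$. Thus $\theta-\ad_\mu$
maps $X$ into $\sum_{i<p}A\otimes A_i$. Since $\mu\in J\otimes A$, we also have
$\ad_\mu(\ell_j)=\ell_j\mu-\mu\ell_j\in J\otimes A$. So the induction hypothesis
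applies to $\theta-\ad_\mu$.
\end{proof}

\section{The construction}\label{s:constr}

In this section we define an algebra with a group action and show that it is free
when the action is ignored.

Let $G$ be a finite group acting on $A$ by degree preserving ring automorphisms.
The induced action on $K=A_0$ may be nontrivial. Until the end of Section
\ref{s:iso} we assume that $\sigma\in G$ and $z\in A$ satisfy the following
conditions.
\begin{enumerate}
\item[(a)] The order $e$ of $\sigma$ is coprime to $d$.
\item[(b)] There is $\zeta\in K\setminus\{0,1\}$ such that
$\sigma(\alpha w_j)=\zeta\alpha w_j$ for all $j$.
\item[(c)] The element $z$ is homogeneous of degree $q\ge1$, and the elements
$g(z)$, $g\in G$, are linearly independent over $K$.
\end{enumerate}
Note that $\sigma\ne1$ by (b). Such data will be exhibited in Sections
\ref{s:forms} and \ref{s:groups}. We write
$$z_g=g(z),\qquad \ell_{g,j}=g(\ell_j),\qquad J_g=g(J).$$

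Let $E$ be the $A$-bimodule with generators $r_g$ and $a_{g,j}$, where $g\in G$
and $j\in\Z/d\Z$, and relations
\begin{equation}\label{e:rel}
z_g\,a_{g\sigma,j+1}-a_{g,j}=r_g\,\ell_{g,j}\qquad(g\in G,\ j\in\Z/d\Z).
\end{equation}
Let
$$B=B_0\oplus B_1\oplus B_2\oplus\cdots=A\oplus E\oplus(E\otimes_AE)\oplus\cdots$$
be its tensor algebra. In other words, $B$ is the $K$-algebra generated by $X$ and
the $r_g$, $a_{g,j}$, subject to \eqref{e:rel}. The rules $h(r_g)=r_{hg}$ and
$h(a_{g,j})=a_{hg,j}$ permute the relations. They extend the action of $G$ on $A$
to an action on $B$ which preserves every $B_i$.

\begin{proposition}\label{p:free}
The bimodule $E$ is free of rank $|G|$. Hence $B$ is a free $K$-algebra of rank
$m+|G|$.
\end{proposition}

\begin{proof}
Let $\Lambda=G\times\Z/d\Z$. The coefficients of the relations \eqref{e:rel} are
the rows of a matrix $(\Phi\ \ \Psi)$ over $R$, where the columns of $\Phi$
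correspond to the $a_{g,j}$ and those of $\Psi$ to the $r_g$. We claim that the
map on columns
$$(\Phi\ \ \Psi):R^\Lambda\oplus R^G\to R^\Lambda$$
is surjective and that its kernel is a free right $R$-module. The kernel then has
rank $|G|$, and $(\Phi\ \ \Psi)U=(I\ \ 0)$ for an invertible matrix $U$. This
shows that $E$ is free of rank $|G|$. If $T$ is a basis of $E$, then $X\cup T$
freely generates $B$.

The entries of $\Phi$ lie in $A\otimes1$ and its constant term is $-I$. So $\Phi$
is injective, and its cokernel is $C\otimes A^{\op}$, where $C$ is the right
$A$-module with generators $c_{g,j}$ and relations
$c_{g,j}z_g=c_{g\sigma,j+1}$. It is therefore enough to prove the claim for the
map $\pi:R^G\to C\otimes A^{\op}$ induced by $-\Psi$. This map sends the standard
basis to the elements
$$v_g=\sum_jc_{g,j}\otimes\ell_{g,j}.$$
Put $z_g^{(i)}=z_gz_{g\sigma}\cdots z_{g\sigma^{i-1}}$, so that
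\begin{equation}\label{e:path}
c_{g,j}\,z_g^{(i)}=c_{g\sigma^i,j+i}\qquad(i\ge0).
\end{equation}
By (a) there is $k\ge0$ with $k\equiv0\pmod d$ and $k\equiv-1\pmod e$. Then
$$v_{g\sigma}\big(z_{g\sigma}^{(k)}\otimes1\big)
=\sum_jc_{g,j}\otimes\ell_{g\sigma,j},$$
and (b) gives
$$v_g-g(\zeta)^{-1}v_{g\sigma}\big(z_{g\sigma}^{(k)}\otimes1\big)
=\big(1-g(\zeta)^{-1}\big)\,c_{g,0}\otimes1 .$$
The scalar on the right is nonzero. Choose one element $g$ in each left coset of
$\langle\sigma\rangle$. Since $g\sigma\ne g$, a change of basis of $R^G$ replaces
$v_g$ by $c_{g,0}\otimes1$ and keeps the other $v_h$. By (a) and \eqref{e:path},
$c_{g,0}A$ contains $c_{h,j}$ for all $h\in g\langle\sigma\rangle$ and all $j$. So
a further change of basis replaces $v_h$ by $0$ for every
$h\in g\langle\sigma\rangle\setminus\{g\}$. In the new basis we have
$\pi=\pi_0\otimes\id$ for a surjective homomorphism $\pi_0:A^G\to C$. The right
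$A$-module $\ker\pi_0$ is free, and hence $\ker\pi=\ker\pi_0\otimes A^{\op}$ is
free over $R$.
\end{proof}

We make $E$ a filtered bimodule by letting $E_{\le p}$ be the span of the elements
\begin{equation}\label{e:filt}
u\,a_{g,j}\,v\ \ (\deg u\le p)\quad\mbox{and}\quad u\,r_g\,v\ \ (\deg u\le p-q),
\end{equation}
where $u,v\in A$. Let $H=\bigoplus_{g\in G}Af_gA$ be the free bimodule on
generators $f_g$ of degree $0$, with $G$ acting by $h(uf_gv)=h(u)f_{hg}h(v)$. The
next lemma describes $\gr E$. For use in Section \ref{s:iso} we state it for more
general $z$ and $\ell_j$.

\begin{lemma}\label{l:gr}
Let $E$ be defined by \eqref{e:rel} and \eqref{e:filt}, where $z\in A$ is any
element of degree $q\ge1$ and the $\ell_j\in A$ are any right linearly
independent elements. Let $\bar z_g$ be the leading form of $z_g$. Then
$$[a_{g\sigma,j+1}]_0\mapsto f_g\ell_{g,j},\qquad [r_g]_q\mapsto\bar z_gf_g$$
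defines a $G$-equivariant embedding of graded bimodules $\gr E\to H$. Its image
has degree zero component $\bigoplus_gf_gJ_g$, and its cokernel is
$\bigoplus_g\,(A/A\bar z_g)\otimes(A/J_g)$.
\end{lemma}

\begin{proof}
Let $P$ be the free bimodule on the $a_{g,j}$ and the $r_g$, graded in accordance
with \eqref{e:filt}. The leading forms of the relations \eqref{e:rel} are
$$\omega_{g,j}=\bar z_g\,a_{g\sigma,j+1}-r_g\,\ell_{g,j}.$$
They are linearly independent over the domain $R$, because $a_{g\sigma,j+1}$
occurs in $\omega_{g,j}$ only. Hence the leading form of any $R$-linear
combination of the relations is a combination of the $\omega_{g,j}$. That is,
$\gr E=P/\sum R\cdot\omega_{g,j}$.

The formulas in the statement define an equivariant homomorphism $P\to H$ that
kills the $\omega_{g,j}$. Its kernel is the sum, over $g\in G$, of the sets of
elements $\sum_j\xi_j\cdot a_{g\sigma,j+1}-\eta\cdot r_g$ with $\xi_j,\eta\in R$
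and
$$\sum_j\xi_j(1\otimes\ell_{g,j})=\eta(\bar z_g\otimes1).$$
Read this equation in $(A/A\bar z_g)\otimes A^{\op}$. As the $\ell_{g,j}$ are
right linearly independent in $A$, we obtain $\xi_j=\mu_j(\bar z_g\otimes1)$ for
some $\mu_j\in R$. Then $\eta=\sum_j\mu_j(1\otimes\ell_{g,j})$, and our element
equals $\sum_j\mu_j\cdot\omega_{g,j}$. So $\gr E$ embeds into $H$. The image is
$\bigoplus_g(A\bar z_gf_gA+Af_gJ_g)$, which gives the remaining assertions.
\end{proof}

From now on we identify $\gr E$ with its image in $H$.

\section{The key lemma}\label{s:key}

The goal of this section is Lemma \ref{l:key}, which computes the degree of the
image of an invariant element of $E$ under a homomorphism or a connection. It
applies to the following class of targets.

\begin{definition}
A {\bf saturated bimodule} is a filtered bimodule $M$ together with an embedding
of graded bimodules $\gr M\subseteq L=A\otimes V\otimes A$ such that, for all
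$c\in L$ and $g\in G$, the inclusion $cJ_g\subseteq\gr M$ implies $c\in\gr M$.
\end{definition}

The bimodule $M=E\otimes A$, filtered by the subspaces $E_{\le p}\otimes A$, is
saturated. Here $L=H\otimes A$ and $V=\bigoplus_gf_gA$, and
$L/\gr M=(H/\gr E)\otimes A$ is a free right $A$-module.

For every saturated bimodule, left multiplication by $z_g$ is injective on $L$,
and
\begin{equation}\label{e:tf}
L/z_gL=(A/z_gA)\otimes V\otimes A\quad\mbox{is a free right $A$-module.}
\end{equation}
This leads to a division algorithm.

\begin{lemma}\label{l:div}
Let $M$ be a saturated bimodule, $g\in G$ and $p\in\Z$. Suppose that
$\rho,\xi_j\in M$ satisfy $\rho\,\ell_{g,j}-z_g\xi_j\in M_{\le p}$ for all $j$.
Then there is $b\in M$ such that
$$\rho-z_gb\in M_{\le p}\quad\mbox{and}\quad
\xi_j-b\,\ell_{g,j}\in M_{\le p-q}\ \mbox{ for all $j$.}$$
\end{lemma}

\begin{proof}
Take $t\ge p$ with $\rho\in M_{\le t}$ and $\xi_j\in M_{\le t-q}$ for all $j$. If
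$t=p$, let $b=0$. If $t>p$, then $[\rho]_t\,\ell_{g,j}=z_g[\xi_j]_{t-q}$ for all
$j$. By \eqref{e:tf} we have $[\rho]_t=z_gc$ for some $c\in L_{t-q}$, and then
$[\xi_j]_{t-q}=c\,\ell_{g,j}$. Thus $cJ_g\subseteq\gr M$, so $c=[b']_{t-q}$ for
some $b'\in M_{\le t-q}$. Replacing $\rho$ by $\rho-z_gb'$ and $\xi_j$ by
$\xi_j-b'\ell_{g,j}$ preserves the hypothesis and lowers $t$ by one. The lemma
follows by induction.
\end{proof}

The {\bf order} of a linear map $\nabla$ from $E$ to a filtered bimodule $M$ is the
least integer $\nu$ such that
$$\nabla(a_{g,j})\in M_{\le\nu}\quad\mbox{and}\quad\nabla(r_g)\in M_{\le\nu+q}$$
for all $g$ and $j$. It is $-\infty$ if $\nabla$ kills all the generators. If
$\nabla$ is a bimodule homomorphism, or if $(\theta,\nabla)$ is a connection, then
\eqref{e:rel} yields
\begin{equation}\label{e:nabla}
\nabla(r_g)\,\ell_{g,j}-z_g\nabla(a_{g\sigma,j+1})
=-\nabla(a_{g,j})-\varepsilon_{g,j}.
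\end{equation}
Here $\varepsilon_{g,j}=0$ for a homomorphism, while for a connection
\begin{equation}\label{e:eps}
\varepsilon_{g,j}=r_g\,\theta(\ell_{g,j})\in M_{\le q},\qquad
[\varepsilon_{g,j}]_q=z_gf_g\,\theta(\ell_{g,j}).
\end{equation}

\begin{lemma}\label{l:key}
Let $\nabla:E\to M$ have order $\nu$, and assume that one of the following holds:
\begin{enumerate}
\item[(i)] $M$ is saturated and $\nabla$ is a nonzero bimodule homomorphism;
\item[(ii)] $M=E\otimes A$, $(\theta,\nabla)$ is a connection, and $\nu\ge q$.
\end{enumerate}
Then $\nu\ge q$, and every nonzero $G$-invariant $s\in E$ satisfies
$$\nabla(s)\ne0\quad\mbox{and}\quad\deg\nabla(s)=\deg s+\nu.$$
\end{lemma}

\begin{proof}
In both cases $\nu$ is an integer, $\varepsilon_{g,j}\in M_{\le\nu}$, and
$[\varepsilon_{g,j}]_\nu\in z_gL$. The right hand side of \eqref{e:nabla} lies in
$M_{\le\nu}$, so Lemma \ref{l:div} allows us to write
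\begin{equation}\label{e:split}
\nabla(r_g)=z_gb_g+\rho_g,\qquad
\nabla(a_{g\sigma,j+1})=b_g\ell_{g,j}+\xi_{g,j}
\end{equation}
with $b_g\in M$, $\rho_g\in M_{\le\nu}$ and $\xi_{g,j}\in M_{\le\nu-q}$. From
$z_gb_g\in M_{\le\nu+q}$ we get $b_g\in M_{\le\nu}$. Setting $\beta_g=[b_g]_\nu$, we
have
\begin{equation}\label{e:top}
[\nabla(r_g)]_{\nu+q}=z_g\beta_g,\qquad
[\nabla(a_{g\sigma,j+1})]_\nu=\beta_g\ell_{g,j}.
\end{equation}
By the minimality of $\nu$, at least one $\beta_g$ is nonzero.

Now substitute \eqref{e:split} into the left hand side of \eqref{e:nabla}. The
terms containing $b_g$ cancel. Taking classes in degree $\nu$, and writing
$h=g\sigma^{-1}$, we find that
$$[\rho_g]_\nu\,\ell_{g,j}+\beta_h\,\ell_{h,j-1}\in z_gL\quad\mbox{for all $j$.}$$
For $j=0,1$ this says that the row $([\rho_g]_\nu,\ \beta_h)$ is annihilated,
modulo $z_gL$, by the matrix
$$\begin{pmatrix}\ell_{g,0}&\ell_{g,1}\\ \ell_{h,-1}&\ell_{h,0}\end{pmatrix}.$$
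By \eqref{e:ell} the constant term of this matrix is the identity, so it
annihilates no nonzero row over $A$. In view of \eqref{e:tf} we conclude that
\begin{equation}\label{e:beta}
\beta_h\in z_{h\sigma}L\quad\mbox{for all $h\in G$.}
\end{equation}
In particular, $\nu\ge q$.

Let $s\ne0$ be invariant and of degree $p$. Write $s$ as a sum of elements $utv$ as
in \eqref{e:filt}, where $t$ is one of the generators. The difference
$\nabla(utv)-u\nabla(t)v$ is zero in case (i). In case (ii) it equals
$ut\,\theta(v)$, and lies in $M_{\le p}\subseteq M_{\le p+\nu-1}$. Therefore
$\nabla(s)\in M_{\le p+\nu}$. Moreover, comparing \eqref{e:top} with Lemma
\ref{l:gr} shows that
$$[s]_p=\sum_{g\in G}s_g\cdot f_g\quad\mbox{implies}\quad
[\nabla(s)]_{p+\nu}=\sum_{g\in G}s_g\cdot\beta_g,$$
where $s_g\in A_p\otimes A^{\op}$. As $[s]_p$ is nonzero and invariant, we have
$s_{hg}=h(s_g)$ for all $g,h\in G$, and so all the $s_g$ are nonzero. Since $L$ is
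a free module over the domain $R$, at least one summand $s_g\cdot\beta_g$ is
nonzero. By \eqref{e:beta},
$$s_g\cdot\beta_g\in A_p\,z_{g\sigma}\,A_{\nu-q}\otimes V\otimes A.$$
The sum of these subspaces over $g\in G$ is direct, by (c) and because
multiplication identifies $A_p\otimes A_q\otimes A_{\nu-q}$ with $A_{p+\nu}$. Hence
$[\nabla(s)]_{p+\nu}\ne0$.
\end{proof}

\section{Double derivations}\label{s:der}

In this section we prove that the action of $G$ on $B$ determines the subalgebra
$A$. We first deal with connections. No compatibility with $G$ is required of the
connections and derivations below.

\begin{proposition}\label{p:flat}
Let $(\theta,\nabla)$ be a connection on $E$. If $\nabla(s)=0$ for some nonzero
$G$-invariant $s\in E$, then $\theta=0$ and $\nabla=0$.
\end{proposition}

\begin{proof}
Let $M=E\otimes A$. By Lemma \ref{l:key}(ii), the order of $\nabla$ is less than
$q$. Consider \eqref{e:nabla} for $g=1$. By \eqref{e:eps}, its right hand side
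lies in $M_{\le q}$ and has class $-zf_1\theta(\ell_j)$ in degree $q$. Lemma
\ref{l:div} with $p=q$ therefore provides $\rho\in M_{\le q}$ and
$\xi_j\in M_{\le0}$ such that
$$[\rho]_q\,\ell_j-z[\xi_j]_0=-zf_1\theta(\ell_j)\quad\mbox{for all $j$.}$$
By \eqref{e:tf} we have $[\rho]_q=z\beta$ with
$\beta\in L_0=\bigoplus_gf_gA\otimes A$. Cancelling $z$ and using Lemma
\ref{l:gr}, we get
$$\beta\ell_j+f_1\theta(\ell_j)=[\xi_j]_0\in\bigoplus_gf_gJ_g\otimes A.$$
Let $f_1\gamma$, with $\gamma\in A\otimes A$, be the component of $\beta$ in
$f_1A\otimes A$. Then $\gamma\ell_j+\theta(\ell_j)\in J\otimes A$. Since also
$\ell_j\gamma\in J\otimes A$, Lemma \ref{l:inner} applies to $\theta-\ad_\gamma$.
Hence $\theta=\ad_\mu$ for some $\mu\in A\otimes A$.

It follows that $\psi(t)=\nabla(t)-t\mu$ defines a bimodule homomorphism
$E\to M$. We have $\psi(s)=-s\mu\in M_{\le\deg s}$, so $\psi=0$ by Lemma
\ref{l:key}(i). Thus $s\mu=0$. As $E$ is a free right $A$-module and $s\ne0$, this
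forces $\mu=0$. Therefore $\theta=0$ and $\nabla=0$.
\end{proof}

\begin{theorem}\label{t:char}
An element $b\in B$ lies in $A$ if and only if some nonzero double derivation of
$B$ vanishes on the $G$-orbit of $b$.
\end{theorem}

\begin{proof}
Let $T$ be a basis of the bimodule $E$, and fix $t\in T$. The algebra $B$ is free
on $X\cup T$, and $B_i$ is spanned by the words with exactly $i$ letters from $T$.
In particular, each $B_i$ is free both as a left and as a right $A$-module. The
double derivation that sends $t$ to $1\otimes1$ and kills the other free
generators vanishes on $A$. This proves one implication.

Suppose that $b\notin A$ and that a double derivation $\partial\ne0$ vanishes on
the orbit of $b$. Since $B$ is finitely generated, $\partial$ is a finite sum of
homogeneous double derivations. Passing to the top components of $\partial$ and
$b$, we may assume that $\partial$ is homogeneous and that $0\ne b\in B_k$ with
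$k\ge1$. We will produce a connection that contradicts Proposition \ref{p:flat}.

Let $i$ be the largest integer with
$\partial(B)\subseteq B\otimes\bigoplus_{j\ge i}B_j$. Choose a right $A$-linear map
$\phi:B\to A$ that vanishes on $B_j$ for $j\ne i$ and satisfies
$(\id\otimes\phi)\circ\partial\ne0$. Let $D:B\to B\otimes A$ be $\partial$ followed
by the map $u\otimes v\mapsto ut\otimes\phi(v)$. Then $D\ne0$ and, by the choice of
$i$,
\begin{equation}\label{e:fox}
D(uv)=uD(v)+D(u)v_0\qquad(u,v\in B),
\end{equation}
where $v_0$ is the component of $v$ in $A$. There is an integer $c$ such that
$D(B_j)\subseteq B_{j+c}\otimes A$ for all $j$. By \eqref{e:fox}, $D$ does not
vanish on $A\oplus E$. Its values lie in $Bt\otimes A$, so $c\ge0$.

Next we find an invariant element of $E$ killed by $D$. Let $(u_\lambda)$ be a basis
of the right $A$-module $B_{k-1}$, and write $b=\sum_\lambda u_\lambda s_\lambda$
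with $s_\lambda\in E$. For $g\in G$, formula \eqref{e:fox} gives
$$0=D(g(b))=\sum_\lambda g(u_\lambda)\,D(g(s_\lambda)).$$
The elements $g(u_\lambda)$ again form a basis of $B_{k-1}$, and
$B_{k+c}=B_{k-1}\otimes_AB_{c+1}$. Hence $D(g(s_\lambda))=0$ for all $g$ and
$\lambda$. Pick $\lambda$ with $s_\lambda\ne0$ and put
$$s=\sum_{g\in G}z_g\,g(s_\lambda)\in E.$$
This element is invariant, and $D(s)=0$ by \eqref{e:fox}. It is nonzero, because
$E$ is a free left $A$-module and the $z_g$ are right linearly independent over $A$
by (c).

Finally, a left $A$-linear map $\chi:B_c\to A$ induces a map
$\chi':B_{c+1}=E\otimes_AB_c\to E$. By \eqref{e:fox}, the maps
$$\theta=(\chi\otimes\id)\circ D|_A\quad\mbox{and}\quad
\nabla=(\chi'\otimes\id)\circ D|_E$$
form a connection on $E$, and $\nabla(s)=0$. Since $B_c$ is a free left $A$-module
and $D$ does not vanish on $A\oplus E$, we can choose $\chi$ so that $\theta$ and
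$\nabla$ are not both zero. This contradicts Proposition \ref{p:flat}.
\end{proof}

\begin{corollary}\label{c:indec}
The algebra $B$ is not the free product of two proper $G$-stable subalgebras.
\end{corollary}

\begin{proof}
Suppose that $B=C_1*C_2$, where $C_1$ and $C_2$ are proper and $G$-stable. Then
neither of them equals $K$. The double derivation that is zero on $C_1$ and agrees
with $\ad_{1\otimes1}$ on $C_2$ is nonzero. So $C_1\subseteq A$ by Theorem
\ref{t:char}. By symmetry $C_2\subseteq A$, which is impossible as $B\ne A$.
\end{proof}

\section{Isomorphisms}\label{s:iso}

We now show that the parameter $N$ in \eqref{e:words} produces infinitely many
different examples. The reason is the following property of the right ideal $J$.

\begin{lemma}\label{l:ann}
Let $I$ be a right ideal of $A$ generated by fewer than $N-2$ elements. If
$v\in A/I$ satisfies $vJ_g=0$ for some $g\in G$, then $v=0$.
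\end{lemma}

\begin{proof}
Applying $g^{-1}$, we may assume that $g=1$. Suppose that $v\ne0$. By
\eqref{e:ell},
$$vx^iy=0\ \ (2\le i<N)\quad\mbox{and}\quad vx^Ny=-\alpha^{-1}v\ne0.$$
The elements $vx^i$, $2\le i<N$, are linearly independent over $K$. Indeed, if
$\sum_{i=2}^k\lambda_ivx^i=0$ with $k<N$, then multiplication by $x^{N-k}y$ gives
$\lambda_k=0$. All these elements are killed by $y$. So the kernel of
$$(A/I)^X\to A/I,\qquad (v_u)_{u\in X}\mapsto\sum_{u\in X}v_uu,$$
has dimension at least $N-2$. This kernel is $\Tor_1^A(A/I,K)$, where
$K=A/\bigoplus_{u\in X}Au$. But $\Tor_1^A(A/I,K)$ embeds into $I\otimes_AK$, whose
dimension is less than $N-2$. This is a contradiction.
\end{proof}

Keep $A$, the action of $G$ on $A$, and $\sigma$, $z$, $\alpha$ fixed. Let $d'$,
$\ell_j'$, $E'$, $B'$ be the objects obtained from a second family of words
\eqref{e:words}, with parameter $N'$, which also satisfies (a) and (b).

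\begin{proposition}\label{p:iso}
If $N>d'+2$, then there is no $G$-equivariant isomorphism of $K$-algebras
$B\to B'$.
\end{proposition}

\begin{proof}
Let $\Theta$ be such an isomorphism. By Theorem \ref{t:char} it restricts to an
equivariant automorphism $\varphi$ of $A$. Let $M$ be $E'$ with the bimodule
structure twisted by $\varphi$, so that $u\otimes v$ sends $s$ to
$\varphi(u)s\varphi(v)$. For $s\in E$ let $\Theta_0(s)\in A$ and $\psi(s)\in E'$ be
the components of $\Theta(s)$ of degree $0$ and $1$. Then $\psi:E\to M$ is an
equivariant bimodule homomorphism.

We claim that $\psi$ is bijective. The map $\varphi^{-1}\Theta_0:E\to A$ is a
bimodule homomorphism. Hence there is an automorphism $\eta$ of $B$ that fixes $A$
pointwise and sends $s\in E$ to $s-\varphi^{-1}\Theta_0(s)$. The isomorphism
$\Theta\eta$ maps $A$ onto $A$, and it maps $B_+=\bigoplus_{i>0}B_i$ into, hence
onto, $B'_+$. So it induces a bijection $B_+/B_+^2\to B'_+/(B'_+)^2$, and this
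bijection is $\psi$.

Since $\varphi$ is equivariant, the bimodule $M$ has the presentation
\eqref{e:rel} formed with $\varphi^{-1}(z)$ and the $d'$ elements
$\varphi^{-1}(\ell_j')$. Filter $M$ according to this presentation. By Lemma
\ref{l:gr} we have $\gr M\subseteq H$, and as a right $A$-module $H/\gr M$ is a
direct sum of modules $A/I$, with each $I$ generated by $d'$ elements. By Lemma
\ref{l:ann}, $M$ is saturated. Lemma \ref{l:key}(i) now shows that
$\deg\psi(s)\ge1$ for every nonzero invariant $s\in E$. As $\psi$ is bijective and
equivariant, $M$ has no invariant element of degree $0$. However, by Lemma
\ref{l:gr}, $\sum_ga_{g,0}\in M$ is such an element.
\end{proof}

There are arbitrarily large $N$ for which $d=N+2m-3$ is coprime to $e$. We can
therefore choose integers $N_i\ge2$ such that
\begin{equation}\label{e:seq}
\gcd(N_i+2m-3,\,e)=1\quad\mbox{and}\quad N_{i+1}\ge N_i+2m\qquad(i=1,2,\dots).
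\end{equation}
Proposition \ref{p:iso} applies to any two members of this sequence.

\section{Forms}\label{s:forms}

We can now prove the main result, by letting $G$ be a Galois group that acts on
coefficients.

\begin{theorem}\label{t:forms}
Let $K/F$ be a nontrivial finite Galois extension and let $n\ge[K:F]+2$. There are
infinitely many pairwise nonisomorphic $F$-algebras $S$ such that
$$K\otimes_FS\cong K\langle x_1,\dots,x_n\rangle$$
and $S$ is not the free product of two proper subalgebras. In particular, none of
them is a free algebra.
\end{theorem}

\begin{proof}
Let $G=\Gal(K/F)$ and $m=n-|G|\ge2$. Let $G$ act on $A=K\langle X\rangle$ through
the coefficients. Choose $\sigma\ne1$ in $G$ and $\alpha\in K$ with
$\sigma(\alpha)\ne\alpha$, and take all the powers $y^*$ in \eqref{e:words} to be
$1$. Then (b) holds with $\zeta=\sigma(\alpha)/\alpha$. Let $(\gamma_i)$ be a basis
of $K$ over $F$, let $v_i$ be distinct words of the same length $q$, and put
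$z=\sum_i\gamma_iv_i$. The square matrix $(g(\gamma_i))_{g,i}$ is invertible, so (c)
holds. Finally, (a) holds for every $N$ in the sequence \eqref{e:seq}.

For each such $N$ let $S=B^G$. By Galois descent for vector spaces
\cite[Section 2.3]{GS}, the natural map $K\otimes_FS\to B$ is an isomorphism. By
Proposition \ref{p:free}, $B$ is free of rank $n$. A decomposition of $S$ as a free
product of proper subalgebras would extend to a $G$-stable decomposition of $B$,
contrary to Corollary \ref{c:indec}. An isomorphism between the algebras $S$
belonging to two different $N$ would extend to an equivariant isomorphism between
the corresponding algebras $B$, contrary to Proposition \ref{p:iso}.
\end{proof}

\begin{corollary}
The free algebra $\mathbb C\langle x_1,\dots,x_n\rangle$ has infinitely many
pairwise nonisomorphic real forms for every $n\ge4$.
\end{corollary}

The smallest instance of the construction can be written out in full.

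\begin{example}\label{ex:real}
Take $K/F=\mathbb C/\mathbb R$, $X=\{x,y\}$, $N=2$, $\alpha=i$ and $z=x+iy$. Then
$d=3$ and
$$\ell_0=1+ix^2y,\qquad \ell_1=iyxyx,\qquad \ell_2=iy^3x.$$
Write $r_1=s+it$ and $a_{1,j}=u_j+iv_j$ with invariant $s,t,u_j,v_j$, and separate
real and imaginary parts in \eqref{e:rel}. We find that $S$ is the real algebra
with ten generators $x,y,s,t,u_0,u_1,u_2,v_0,v_1,v_2$ and six relations
\begin{align*}
xu_1+yv_1-u_0&=s-tx^2y, & yu_1-xv_1-v_0&=t+sx^2y,\\
xu_2+yv_2-u_1&=-tyxyx, & yu_2-xv_2-v_1&=syxyx,\\
xu_0+yv_0-u_2&=-ty^3x, & yu_0-xv_0-v_2&=sy^3x.
\end{align*}
This algebra is not free, but its complexification is free of rank four.
\end{example}

Our forms do not yield nontrivial forms of affine space. Indeed, $S$ is the tensor
algebra of the $F\langle X\rangle$-bimodule $E^G$, so its abelianization is the
symmetric algebra of an $F[X]$-module $Q$. By Proposition \ref{p:free},
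$K\otimes_FQ$ is free of finite rank. Hence $Q$ is finitely generated and
projective, and therefore free by the Quillen--Suslin theorem \cite{Qui,Sus}. The
abelianization of $S$ is thus a polynomial algebra.

\section{Finite groups of automorphisms}\label{s:groups}

In this last section we let $G$ act trivially on $K$, and obtain nonlinearizable
actions of all nontrivial finite groups.

\begin{theorem}\label{t:groups}
Let $G$ be a nontrivial finite group and let $K$ be a field containing a primitive
$|G|$-th root of unity. Assume that $n\ge2|G|$, or that $G$ is cyclic and
$n\ge|G|+2$. Then $G$ has infinitely many pairwise nonconjugate faithful actions on
$K\langle x_1,\dots,x_n\rangle$ by $K$-algebra automorphisms, none of which is
linearizable.
\end{theorem}

\begin{proof}
Put $m=n-|G|$. We first choose a representation of $G$ on the $m$-dimensional space
$A_1$, which determines the action on $A$, together with $\sigma$ and $z$. In each
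case $\zeta$ denotes a primitive root of unity of the same order $e$ as $\sigma$.

If $n\ge2|G|$, let $A_1$ be the direct sum of the regular representation and a
trivial one, and let $z$ generate the regular summand. Then (c) holds. Take any
$\sigma\ne1$, and let $X$ be a basis of eigenvectors of $\sigma$ such that
$\sigma(x)=x$ and $\sigma(y)=\zeta y$.

If $G$ is cyclic, let $\sigma$ be a generator. Let it send $y$ to $\zeta y$ and fix
the other letters. Then $z=\sum_{i=0}^{e-1}x^{e-1-i}y^i$ satisfies (c), because the
Vandermonde matrix $(\zeta^{ik})_{0\le i,k<e}$ is invertible.

In both cases every word is an eigenvector of $\sigma$, with eigenvalue a power of
$\zeta$, and the words $x^iy$ have eigenvalue $\zeta$. Choose the powers $y^*$ in
\eqref{e:words} so that the remaining words have eigenvalue $\zeta$ as well, and let
$\alpha=1$. Then (b) holds. Letting $N$ run through the sequence \eqref{e:seq}, we
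obtain from Propositions \ref{p:free} and \ref{p:iso} infinitely many pairwise
nonconjugate actions on a free algebra $B$ of rank $n$. They are faithful by (c).

Suppose that one of them preserves the span $W$ of a set of free generators of $B$.
As $B\ne A$, there is $b\in W\setminus A$. Its orbit spans a subspace $W'$ of $W$ of
dimension at most $|G|<n$. Any nonzero linear map $W\to B\otimes B$ that vanishes on
$W'$ extends to a nonzero double derivation of $B$ vanishing on the orbit of $b$.
This contradicts Theorem \ref{t:char}.
\end{proof}

\begin{corollary}
Let $K$ be a field of characteristic different from $2$ and let $n\ge4$. Then
$\Aut K\langle x_1,\dots,x_n\rangle$ has infinitely many conjugacy classes of
elements of order two.
\end{corollary}

\end{document}
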